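\documentclass[12pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,hyperref}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\nn}{{\mathfrak n}}
\newcommand{\pp}{{\mathfrak p}}

\newtheorem{pro}{Proposition}[section]
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

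\begin{document}

\title[Solvable groups of birational transformations]
{Derived length of solvable groups of birational transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{MSC-class. Primary: 14E07, 20F16; Secondary: 14G40, 37P20}
\maketitle

\section*{Abstract}
We prove that the derived length of a solvable subgroup of the Cremona group
$\Bir(\PP^{n}_{\C})$ is bounded by a function of $n$. The same bound holds for
all rationally connected varieties of dimension $n$. For an arbitrary variety
in characteristic zero there is a bound that depends only on the variety.
No finiteness condition is imposed on the group, and we do not pass to a
subgroup of finite index.

\section{Introduction}
A theorem of Zassenhaus \cite{Zassenhaus} says that solvable groups of
$r \times r$ matrices have derived length at most a number $\rho(r)$ that
depends only on $r$. Newman \cite{Newman} found the optimal function $\rho$,
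which grows like $\log r$.

Martelo and Rib\'{o}n \cite{MR} showed that this phenomenon persists in an
infinite dimensional group: a solvable group of germs of biholomorphisms of
$(\C^{n},0)$ has derived length at most $2n-1+\rho(n)$. Rib\'{o}n \cite{Ribon}
later obtained the sharp value $2n+1$ for $2 \leq n \leq 5$. These theorems
control solvable groups of transformations that have a fixed point. The global
problem behind them is to control groups that have none. We solve this problem
in the algebraic category.

Let $l(G)$ be the derived length of $G$, and $\Bir(X)$ the group of birational
transformations of a variety $X$. Let $j(n)$ be the largest derived length of a
\emph{finite} solvable subgroup of $\Bir(X)$, where $X$ ranges over the
rationally connected varieties of dimension at most $n$ in characteristic $0$.
This number is finite by the work of Prokhorov, Shramov and Birkar
(theorem \ref{teo:PS}).

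\begin{teo}
\label{teo:main}
Let $X$ be a rationally connected variety of dimension $n \geq 1$ over a field
of characteristic $0$, for instance $\PP^{n}_{\C}$. Every solvable subgroup $G$
of $\Bir(X)$ satisfies
\[ l(G) \leq (2n-1)\, j(n) + C\, n \log (2n), \]
where $C$ is an absolute constant.
\end{teo}

Without rational connectedness no bound in terms of the dimension exists, even
for curves. The statement of Zassenhaus remains true for each variety.

\begin{teo}
\label{teo:all}
Let $X$ be a variety over a field of characteristic $0$. The solvable subgroups
of $\Bir(X)$ have bounded derived length.
\end{teo}

A group has derived length at most $r$ as soon as its finitely generated
subgroups do. Hence two classical properties of linear groups follow at once.

\begin{cor}
Let $X$ be a variety over a field of characteristic $0$. Every locally solvable
subgroup of $\Bir(X)$ is solvable. Every subgroup of $\Bir(X)$ has a largest
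solvable normal subgroup.
\end{cor}

For $\Bir(\PP^{2}_{\C})$ Urech \cite{Urech} proved the bound $8$, and Furter and
Hed\'{e}n \cite{FH} recently found the optimal bound $5$. Their proofs use the
action on the Picard--Manin hyperbolic space and classification results for
surfaces. To our knowledge no bound was available for any $n \geq 3$.

The results in higher dimension concern special classes of groups. Regeta,
Urech and van Santen \cite{RUS} proved the bound $2n$ for connected solvable
groups. Abboud \cite{Abboud} showed that a finitely generated nilpotent group of
automorphisms has a finite index subgroup of length at most $n$. Golota
\cite{Golota1,Golota2} showed that a virtually polycyclic group of birational
transformations has a finite index subgroup of length at most $n+1$. An estimate
up to finite index cannot be turned into theorem \ref{teo:main} by adding what
is known about finite subgroups, because torsion-free virtually abelian groups
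can have any derived length (section \ref{sec:exa}). We do not claim that our
bound is optimal.

Here is an outline of the proof. We specialize to a number field. The group $G$
is governed by its action on a normal subgroup $N$ that is nilpotent of class at
most $2$. The rank of $N$ may be arbitrarily large, so this action cannot be
treated directly as a linear group of bounded dimension. We get around this in
three steps.

First we measure birational maps by their heights. The elements of $N$ of
subexponential growth form a subgroup $N_{0}$, and $G$ acts on $N/N_{0}$ through
$GL(n+1,\R)$. Heights grow polynomially on $N_{0}$, with an exponent that depends
only on $n$. Both facts come from one inequality (lemma \ref{lem:circuit}).
The first is modelled on the rank bound of Dinh and Sibony \cite{DS} for
commuting automorphisms. For the iterates of a single map, intermediate growth
of degrees was excluded by Hu \cite{Hu}, and heights were treated by Hu and Song
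\cite{HuSong}. We need a version for groups whose exponent does not depend on
the rank, and we prove it directly. The use of Siu's inequality to compare
degrees of iterates goes back to Dang \cite{Dang} and Xie \cite{Xie}.

Second, polynomial growth lets us count points over a finite field. In any
finitely generated subgroup of $N_{0}$ we find a subgroup of bounded corank that
fixes a point modulo a prime. This returns us to the local setting. The $p$-adic
method \cite{Poonen,CX,Abboud} attaches to the subgroup a Lie algebra of
analytic vector fields, which we study through its rank and its first
integrals, as in \cite{MR}.

Third, we show that the orbits of this Lie algebra become algebraic after a
further bounded loss of rank. The argument follows the proof of the six
exponentials theorem, with Laurent's interpolation determinants \cite{Laurent}
and a zero estimate in the manner of Masser and W\"{u}stholz \cite{MW}. It
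follows that if $N_{0}$ has large rank, then $G$ preserves a fibration or
normalizes an algebraic group with an open orbit. An induction finishes the proof.

Section \ref{sec:height} contains the first step and section \ref{sec:lie} the
other two. The theorems are proved in section \ref{sec:sollen}.

\section{Notations}
All fields have characteristic $0$, except residue fields, and varieties are
geometrically irreducible. We regard birational transformations as
automorphisms of the function field. We write $G^{(i)}$ for the derived series of
$G$. If a group $H$ acts on a field $K$, then $K^{H}$ is the field of invariants.

\begin{teo}[{\cite[Theorem 1.8]{PS16}, \cite[Theorem 1.4]{PS14}, \cite{Birkar}}]
\label{teo:PS}
\leavevmode
\begin{enumerate}
\item There is a number $J(n)$ with the following property. If $X$ is rationally
connected of dimension $n$, every finite subgroup of $\Bir(X)$ has a normal
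abelian subgroup of index at most $J(n)$.
\item If $X$ is a variety over a number field, the finite subgroups of $\Bir(X)$
have bounded order.
\end{enumerate}
\end{teo}
Prokhorov and Shramov proved these statements assuming the boundedness of
terminal Fano varieties, which Birkar established.

\begin{defi}
A \emph{$2$-step group} is a torsion-free nilpotent group of class at most $2$.
The \emph{rank} of a finitely generated $2$-step group $H$ is its Hirsch length.
The \emph{corank} of a subgroup $H'$ is the rank of $H$ minus the rank of $H'$.
\end{defi}
We use standard facts on these groups \cite{Segal}. A subgroup of $H$ that
contains a non-zero power of each member of a generating set has finite index.
If $H'$ has corank $c$ in $H$, then $H' \cap H''$ has corank at most $c$ in $H''$
for every subgroup $H''$.

If $H$ has rank $r$, we fix generators $g_{1},\hdots,g_{r}$ such that the groups
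$H_{i}=\langle g_{i},\hdots,g_{r} \rangle$ form a central series with infinite
cyclic quotients. For an integer $R \geq 1$ we put
\[ \Pi_{R} = \{ g_{1}^{m_{1}} \cdots g_{r}^{m_{r}} : 0 \leq m_{i} < R \}. \]
This set has $R^{r}$ elements. It lies in the set $B_{R}$ of elements of word
length at most $rR$. Implied constants may depend on the field and the group,
but never on $R$.

\begin{lem}
\label{lem:box}
A left or right coset of a subgroup $H'$ of corank $c$ contains at most
$R^{r-c}$ elements of $\Pi_{R}$.
\end{lem}
\begin{proof}
The set $I$ of indices $i$ such that $H' \cap H_{i} \not\subset H_{i+1}$ has
$r-c$ elements. Let $g \neq g'$ be elements of $\Pi_{R}$ in the same coset, and
let $i$ be the first index at which their exponents differ. Both $g^{-1}g'$ and
$g'g^{-1}$ lie in $H_{i} \setminus H_{i+1}$, and one of them lies in $H'$. Thus
$i \in I$. So an element of the coset is determined by $(m_{i})_{i \in I}$.
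\end{proof}

The next lemma is well known.
\begin{lem}
\label{lem:self}
A solvable group $G$ has a normal subgroup $N$, nilpotent of class at most $2$,
that contains its centralizer $C_{G}(N)$.
\end{lem}
\begin{proof}
Let $A$ be a maximal abelian normal subgroup. Let $N$ be maximal among the
normal subgroups such that $A \subset N \subset C_{G}(A)$ and $N/A$ is abelian.
Then $N$ has class at most $2$ and its center is $A$. Suppose $C_{G}(N) \neq A$,
and let $B/A$ be the last non-trivial derived group of $C_{G}(N)/A$. Then $BN/A$
is abelian, so $B \subset N$ by maximality. This gives $B \subset A$, a
contradiction.
\end{proof}

\section{Heights of nilpotent groups}
\label{sec:height}
Let $K$ be a finitely generated extension of $\Q$ of transcendence degree
$e \geq 1$, and put $d=e+1$. A \emph{model} of $K$ is a normal integral scheme,
projective and flat over $\Z$, with function field $K$. We recall the heights
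introduced by Moriwaki \cite{Moriwaki}.

Give $\OO(1)$ the Fubini--Study metric multiplied by $\exp(-1)$. For a tuple
$f=(f_{1},\hdots,f_{q})$ in $K$, let $L_{f}$ be the pull-back of $\OO(1)$ by
$(1:f_{1}:\hdots:f_{q})$, on a model where this map is a morphism. It is a nef
hermitian line bundle. The arithmetic intersection number of $d$ such bundles is
non-negative and does not depend on the model. It is invariant under the action
$gL_{f}=L_{gf}$ of $\Aut(K)$.

Fix a model $\XX$ embedded in a projective space over $\Z$, with affine
coordinates $x$. Put $L=L_{x}$, so that $L^{d}>0$.

\begin{defi}
The \emph{height} of a tuple $f$ is
\[ \hgt(f) = \sum_{\Gamma} w_{\Gamma} \max_{i} (0, - \ord_{\Gamma} f_{i}) +
\int_{\XX(\C)} \log \max_{i} (1,|f_{i}|) \, c_{1}(L)^{e}, \]
where $\Gamma$ runs over the prime divisors of $\XX$ and
$w_{\Gamma}=(L|_{\Gamma})^{e}$.
\end{defi}
For tuples of fixed length we have $\hgt(f)=L_{f} \cdot L^{e}+O(1)$. The product
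formula gives $\hgt(\phi)=\hgt(1/\phi)$ for $\phi \in K^{*}$. All the weights
$w_{\Gamma}$ are positive, and $w_{\Gamma} \geq \deg \Gamma_{\Q}$ if $\Gamma$ is
horizontal. Therefore the polar divisor of $\phi$ on $\XX_{\Q}$ has degree at
most $\hgt(\phi)$.

We need the arithmetic version of Siu's inequality.
\begin{teo}[{Yuan \cite[Theorem 2.2]{Yuan}}]
Let $A$, $B$ be nef hermitian line bundles on a model of $K$, and let $t>0$ be a
rational number with $A^{d} > t d\, (A^{e} \cdot B)$. Then a positive multiple
of $A-tB$ has a non-zero section of supremum norm at most $1$.
\end{teo}
Yuan states this for ample bundles. The nef case follows by adding the same
small ample class to $A$ and $tB$. A bundle with such a section meets every
product of nef bundles non-negatively, and the section can be pulled back to a
model of a larger field. Consequently, if $A^{d}>0$, then
\begin{equation}
\label{equ:siu}
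A^{d} \, (B \cdot \gamma) \leq d \, (A^{e} \cdot B) \, (A \cdot \gamma)
\end{equation}
for every product $\gamma$ of $\trdeg K'$ nef bundles on a model of a finitely
generated extension $K'$ of $K$. By continuity $A$ and $B$ may be positive real
combinations of nef bundles. Taking $A=L$ and $B=L_{f}$, we see that any height
$\hgt'$ on $K'$ satisfies
\begin{equation}
\label{equ:comp}
\hgt'(f) = O(\hgt(f)+1)
\end{equation}
for tuples $f$ in $K$ of fixed length.

\begin{defi}
For $g \in \Aut(K)$ we put $\|g\| = gL \cdot L^{e}$.
\end{defi}
We have $\|g\| \geq 1$ because of the factor $\exp(-1)$ in the metric. Every
$\phi \in K$ is a rational function of $x$, so $\hgt(g\phi)=O(\|g\|)$ for fixed
$\phi$. The invariance of intersection numbers gives
\begin{equation}
\label{equ:inv}
\|ag\| = gL \cdot (a^{-1}L)^{e}.
\end{equation}
By (\ref{equ:siu}) we obtain $\|ag\| \leq (d/L^{d}) \|a\| \|g\|$. Hence the limit
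\[ \nu(g) = \lim_{k \to +\infty} \frac{1}{k} \log \|g^{k}\| \geq 0 \]
exists and is invariant under conjugation.

\begin{defi}
A finitely generated $2$-step group $H \subset \Aut(K)$ has \emph{growth of order
$\omega$} on $K$ if, for each $\phi \in K$, we have $\hgt(g\phi)=O(R^{\omega})$
for $g \in B_{R}$.
\end{defi}
This property passes to subgroups. By (\ref{equ:comp}) it does not depend on the
model. We define the integers
\[ \theta = 4\, d^{\,4d(d+1)} \quad {\rm and} \quad
\omega_{d} = \lceil 8d \log_{2} \theta \rceil . \]
The goal of this section is to prove the next two propositions.

\begin{pro}
\label{pro:poly}
Let $H \subset \Aut(K)$ be a finitely generated $2$-step group on which $\nu$
vanishes. Then $\|g\|=O(R^{\omega_{d}})$ for $g \in B_{R}$. In particular $H$ has
growth of order $\omega_{d}$.
\end{pro}

\begin{pro}
\label{pro:lin}
Let $N \subset \Aut(K)$ be a $2$-step group. Then
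\[ N_{0} = \{ g \in N : \nu(g)=\nu(g^{-1})=0 \} \]
is a subgroup containing $N^{(1)}$. There is an embedding of $N/N_{0}$ in a real
vector space of dimension at most $d$ such that the action of the normalizer of
$N$ extends to a linear action on this space.
\end{pro}

Both rest on the fact that any $d+1$ translates of $L$ satisfy an approximate
linear relation. The coefficients are found by the minimization that defines
Gurvits's capacity of a polynomial \cite{Gurvits}.

\begin{lem}
\label{lem:circuit}
Given $u_{0},\hdots,u_{d} \in \Aut(K)$, there are positive numbers
$c_{0},\hdots,c_{d}$ such that
\[ c_{i} \|a u_{i}\| \leq d \sum_{j \neq i} c_{j} \|a u_{j}\| \]
for all $0 \leq i \leq d$ and $a \in \Aut(K)$.
\end{lem}
\begin{proof}
Put $A_{i}=u_{i}L$ and $S=\sum c_{i}A_{i}$. Since
$S^{d} \geq (\max c_{i})^{d} L^{d}$, the function $S^{d}$ attains a minimum on
the set of positive $c_{i}$ with $\prod c_{i}=1$. At the minimum the numbers
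$c_{i} A_{i} \cdot S^{e}$ are all equal, so they are equal to $S^{d}/(d+1)$.
Inequality (\ref{equ:siu}) gives
\[ (d+1)\, c_{i} A_{i} \cdot \gamma \leq d \; S \cdot \gamma . \]
Now take $\gamma=(a^{-1}L)^{e}$ and use (\ref{equ:inv}).
\end{proof}

\begin{lem}
\label{lem:double}
Suppose $\nu(u)=\nu(u^{-1})=0$. For all $a \in \Aut(K)$ and $k \in \Z$ we have
\[ \|a u^{k}\| \leq \theta^{|k|} \max_{|i| \leq d} \|a u^{i}\| . \]
\end{lem}
\begin{proof}
Put $v_{k}=\|au^{k}\|$, so that $\log v_{k}=o(|k|)$. Lemma \ref{lem:circuit},
applied to $1,u,\hdots,u^{d}$, gives
\begin{equation}
\label{equ:rec}
c_{i} v_{k+i} \leq d \sum_{j \neq i} c_{j} v_{k+j} \quad
(k \in \Z, \ 0 \leq i \leq d).
\end{equation}
Choose $t \in [2,\theta]$ such that any two of the numbers $c_{i}t^{i}$ differ by
a factor greater than $d^{2}$, and likewise for the numbers $c_{i}t^{-i}$. This is
possible because each of these $d(d+1)$ conditions excludes an interval of
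length at most $4 \log d$ for $\log t$.

The sequence $v_{k}t^{-|k|}$ attains its maximum at some $k_{0}$. Suppose
$k_{0} \geq d$, and let $i$ maximize $c_{i}t^{i}$. We have
$v_{k_{0}+j-i} \leq t^{j-i} v_{k_{0}}$ for $0 \leq j \leq d$. So (\ref{equ:rec})
with $k=k_{0}-i$ yields
\[ c_{i} t^{i} \leq d \sum_{j \neq i} c_{j} t^{j} < c_{i}t^{i}, \]
which is absurd. The case $k_{0} \leq -d$ is excluded in the same way, using
$t^{-1}$. Thus $|k_{0}|<d$, and $v_{k} \leq t^{|k|} v_{k_{0}}$ for all $k$.
\end{proof}

\begin{proof}[Proof of prop. \ref{pro:poly}]
Let ${\mathfrak h}$ be the real Mal'cev Lie algebra of $H$. The set $\log H$ is
discrete and contains a lattice of ${\mathfrak h}$, and
\[ \log (ab) = \log a + \log b + \tfrac{1}{2} [\log a, \log b]. \]
Write ${\mathfrak h}={\mathfrak h}_{1} \oplus [{\mathfrak h},{\mathfrak h}]$ and
choose norms on the two summands. We use the norm
$|v_{1}+v_{2}|=|v_{1}|+\epsilon |v_{2}|$, where $0<\epsilon \leq 1$ will be
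small. Let $\Psi(R)$ be the maximum of $\|g\|$ for $|\log g| \leq R$.

Suppose $|\log g| \leq 2R$. Choose $u \in H$ with $\log u = (\log g)/(4d) + w$,
where $|w|$ is bounded independently of $g$ and $\epsilon$. For $|i| \leq d$ we have
\[ \log (g u^{i-4d}) = \frac{i}{4d} \log g +
(i-4d) \left( w + \tfrac{1}{2} [\log g, w] \right) . \]
This vector has norm at most $R/2+C_{1}(1+\epsilon R)$, with $C_{1}$ independent
of $g$, $R$ and $\epsilon$. Fix $\epsilon \leq 1/(4C_{1})$. Then the norm is at
most $R$ for large $R$.

Lemma \ref{lem:double}, with $a=gu^{-4d}$ and $k=4d$, now gives
$\Psi(2R) \leq \theta^{4d} \Psi(R)$ for large $R$. Hence
$\Psi(R)=O(R^{\omega_{d}/2})$. Finally $|\log g|=O(R^{2})$ for $g \in B_{R}$.
\end{proof}

\begin{proof}[Proof of prop. \ref{pro:lin}]
Let $a,b \in N$ and $z=[a,b]$. The identity $z^{k^{2}}=[a^{k},b^{k}]$ shows that
$\nu(z)=\nu(z^{-1})=0$. So $\log \|z^{k}\|=O(\log |k|)$ for $|k| \geq 2$, by
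prop. \ref{pro:poly}. The elements $(ab)^{k}$ and $a^{k}b^{k}$ differ by the
factor $z^{\pm k(k-1)/2}$. Therefore
\begin{equation}
\label{equ:lim}
\nu(ab) = \lim_{k \to +\infty} \frac{1}{k} \log \|a^{k}b^{k}\|
\leq \nu(a)+\nu(b).
\end{equation}
It follows that $\nu$ factors through $N/N^{(1)}$. It extends to a non-negative,
convex, positively homogeneous function on $V=(N/N^{(1)}) \otimes \R$. The set
$V_{0}=\{v : \nu(v)=\nu(-v)=0\}$ is a subspace, invariant under the normalizer of
$N$, and $N_{0}$ is the kernel of $N \to V/V_{0}$. It remains to show that
$\dim V/V_{0} \leq d$. For this we may assume that $N$ is finitely generated.

Let $a_{0},\hdots,a_{d},b_{0},\hdots,b_{d} \in N$. Apply lemma \ref{lem:circuit}
to the elements $b_{i}^{k}$. For each $i$ there is $\tau(i) \neq i$ such that
\[ c_{i} \|a_{i}^{k} b_{i}^{k}\| \leq
d^{2} c_{\tau(i)} \|a_{i}^{k} b_{\tau(i)}^{k}\| . \]
The map $\tau$ has a cycle $I$ of length at least $2$. When we multiply these
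inequalities over $I$, the $c_{i}$ cancel. Some cycle occurs for infinitely many
$k$, and for this cycle (\ref{equ:lim}) gives
\begin{equation}
\label{equ:cycle}
\sum_{i \in I} \nu(a_{i}+b_{i}) \leq \sum_{i \in I} \nu(a_{i}+b_{\tau(i)}).
\end{equation}
There are finitely many cycles. By homogeneity and continuity, any vectors
$a_{i},b_{i} \in V$ satisfy (\ref{equ:cycle}) for some cycle.

Give $V$ a Euclidean structure. Suppose that $\nu$ is differentiable at points
$a_{0},\hdots,a_{d}$, with distinct gradients $\lambda_{0},\hdots,\lambda_{d}$.
Take $b_{i}=t\lambda_{i}$ and let $t \to 0^{+}$. For some cycle we get
\[ 0 \geq \sum_{i \in I} \langle \lambda_{i}, \lambda_{i}-\lambda_{\tau(i)} \rangle
= \frac{1}{2} \sum_{i \in I} |\lambda_{i}-\lambda_{\tau(i)}|^{2}, \]
a contradiction. So $\nu$ has at most $d$ distinct gradients. A convex
homogeneous function is the supremum of the linear forms given by its gradients.
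Hence $V_{0}$ contains the common kernel of at most $d$ linear forms.
\end{proof}

\section{Lie algebras of groups of polynomial growth}
\label{sec:lie}
We keep the field $K$, and we let $k$ be the algebraic closure of $\Q$ in $K$.
In this section $H \subset \Aut(K/k)$ is a finitely generated $2$-step group of
rank $r$ with growth of order $\omega$, where $\omega$ is a positive integer.

\begin{defi}
Let $p$ be an odd prime and $s_{1},\hdots,s_{e}$ a transcendence basis of $K$.
Let $T=\Z_{p}\langle s_{1},\hdots,s_{e} \rangle$ be the $p$-adic completion of
$\Z[s_{1},\hdots,s_{e}]$, and put $\hat{K}=\Frac T$. A \emph{chart} for $H$ is an
embedding $K \subset \hat{K}$ over $\Q(s_{1},\hdots,s_{e})$ with two properties:
\begin{itemize}
\item $K \cap T$ generates the field $K$;
\item the action of $H$ on $K$ is induced by an action on $T$, by
$\Z_{p}$-algebra automorphisms that are the identity modulo $p^{2}$.
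\end{itemize}
\end{defi}
In a chart the series $\log g=-\sum_{i \geq 1} (1-g)^{i}/i$ converges to an
operator that sends $T$ into $p^{2}T$, and $g^{m}=\exp(m \log g)$ for $m \in \Z$.
Since $g^{m}$ is multiplicative for every $m$, the operator $\log g$ is a
derivation (cf. \cite{Poonen,Abboud}). If $z=[g,a]$, then $g^{m}ag^{-m}=z^{m}a$.
Taking logarithms and comparing the terms linear in $m$, we get
$[\log g,\log a]=\log z$.

\begin{defi}
The $\Q_{p}$-span $\nn$ of $\log H$ is the \emph{Lie algebra of the chart}. It is
nilpotent of class at most $2$ and consists of derivations of $\hat{K}$. Its
\emph{rank} is $\dim_{\hat{K}} \hat{K}\nn$.
\end{defi}

The next two propositions say that charts exist and that their rank bounds the
dimension of algebraic orbits, in both cases after a bounded loss of rank in $H$.

\begin{pro}
\label{pro:chart}
Let $t_{1},\hdots,t_{e}$ be a transcendence basis of $K$. Some subgroup of $H$ of
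corank at most $e(\omega+1)$ has a chart with $s_{i}=(t_{i}-\tau_{i})/p$ and
$\tau_{i} \in \Z$.
\end{pro}

\begin{pro}
\label{pro:alg}
Suppose that $H$ has a chart whose Lie algebra has rank $\sigma$. Then $H$ has a
subgroup $H'$ of corank at most $e(e+1)(\omega+1)$ such that
$\trdeg (K/K^{H'}) \leq \sigma$.
\end{pro}

\begin{proof}[Proof of prop. \ref{pro:chart}]
Let $U={\rm Spec}\, {\mathcal A}$ be a non-empty affine open subset of $\XX$ on
which $(t_{1},\hdots,t_{e})$ is an \'{e}tale morphism to ${\mathbb A}^{e}_{\Z}$.
Put ${\rm Jac}(g)=\det (\partial (g t_{i})/\partial t_{j})$.

For almost all primes $\pp$ of $k$ the fiber $U_{\pp}$ is geometrically
irreducible, the generators of $H$ preserve the local ring of its generic point,
and their Jacobians are units in this ring. By the chain rule the same then holds
for all $g \in H$. Take such a prime $\pp$, of degree one over a large prime $p$,
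and put $R=\lfloor p^{1/(\omega+1)} \rfloor$. By the Lang--Weil estimate
$U_{\pp}(\F_{p})$ has between $p^{e}/2$ and $2p^{e}$ elements. The constants
below do not depend on $\pp$.

We say that $y \in U_{\pp}(\F_{p})$ is \emph{good} for $g$ if
$g({\mathcal A}) \subset \OO_{y}$ and ${\rm Jac}(g)$ is a unit of $\OO_{y}$. In
that case $g$ induces an \'{e}tale local homomorphism $\OO_{y'} \to \OO_{y}$ for
some $y' \in U_{\pp}(\F_{p})$. This homomorphism is faithfully flat and is an
isomorphism on fraction fields. Hence $g(\OO_{y'})=\OO_{y}$.

Let $g \in \Pi_{R}$ and fix finitely many generators $\phi$ of ${\mathcal A}$. A
point that is not good for $g$ lies on a horizontal prime divisor that is a pole
of some $g\phi$ or a zero of ${\rm Jac}(g)$. On $\XX_{\Q}$ the poles of $g\phi$
have degree $O(R^{\omega})$. The polar divisor of a derivative
$\partial \psi/\partial t_{j}$ is at most twice that of $\psi$ plus a fixed
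divisor. So the poles of ${\rm Jac}(g)$, and hence its zeros, have degree
$O(R^{\omega})$ too.

A horizontal prime divisor of degree $\beta$ reduces modulo $p$ to a projective
scheme of dimension $e-1$ and degree $\beta$. Such a scheme has at most
$2\beta p^{e-1}$ rational points. The proportion of points that are not good for
$g$ is therefore $O(R^{\omega}/p)=O(1/R)$.

For large $p$ it follows that some point $y$ is good for at least half of the
elements of $\Pi_{R}$. Let $H_{y}$ be the stabilizer of the ring $\OO_{y}$, and
let $c$ be its corank. Two of these elements that give the same point $y'$ lie in
the same right coset of $H_{y}$. Lemma \ref{lem:box} gives
$R^{r}/2 \leq 2p^{e}R^{r-c}$, so $R^{c} \leq 4(R+1)^{e(\omega+1)}$. For large $p$
this forces $c \leq e(\omega+1)$.

Let $\tau_{i} \in \Z$ lift $t_{i}(y)$. The completion of $\OO_{y}$ is
$\Z_{p}[[t_{1}-\tau_{1},\hdots,t_{e}-\tau_{e}]]$. The substitution
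$t_{i}-\tau_{i}=ps_{i}$ embeds it in $T$ and sends the maximal ideal
${\mathfrak m}$ into $pT$. The elements of $H_{y}$ that act trivially on the
finite ring $\OO_{y}/{\mathfrak m}^{3}$ form a subgroup of finite index. They
satisfy $gs_{i} \in s_{i}+p^{2}T$, so they extend to automorphisms of $T$ that are
the identity modulo $p^{2}$.
\end{proof}

We turn to prop. \ref{pro:alg}. We may assume $H \neq 1$, so that
$1 \leq \sigma \leq e$. Choose generators $f=(f_{1},\hdots,f_{q})$ of $K$ that lie
in $T$. Let $R$ be large and put
\[ D=R^{e(\omega+1)}, \quad S=B_{(\sigma+1)R}, \quad
\lambda = \binom{D+\sigma+1}{\sigma+1} . \]

\begin{lem}
\label{lem:det}
Consider the matrix $(P(gf))$, where $P$ runs over the monomials of degree at
most $D$ in $q$ variables and $g$ runs over $S$. For large $R$ its rank is less
than $\lambda$.
\end{lem}
\begin{proof}
Suppose that $\Delta=\det (P_{i}(a_{j}f))$ is a non-zero minor of size $\lambda$.
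Let $v$ be the $p$-adic valuation of $T$, with $v(p)=1$. We estimate $v(\Delta)$
in two ways.

Take as model the normalization in $K$ of $\PP^{e}_{\Z}$, with affine coordinates
$s_{i}$. On $K$ the valuation $v$ is a positive multiple of $\ord_{\Gamma}$ for a
prime divisor $\Gamma$ of this model. So
$v(\Delta)=O(\hgt(1/\Delta))=O(\hgt(\Delta))$. Expanding the determinant in the
definition of the height, we obtain
\begin{equation}
\label{equ:upper}
v(\Delta) = O \Big( \log (\lambda !) + D \sum_{j} \hgt(a_{j}f) \Big)
= O(\lambda D R^{\omega}).
\end{equation}

Put $\xi_{i}=\log g_{i}$ and
$\xi^{\alpha}=\xi_{1}^{\alpha_{1}} \cdots \xi_{r}^{\alpha_{r}}$. An element
$g_{1}^{m_{1}} \cdots g_{r}^{m_{r}}$ of $H$ acts on $T$ as
$\sum_{\alpha} m^{\alpha} \xi^{\alpha}/\alpha !$. The operator
$\xi^{\alpha}/\alpha !$ sends $T$ into $p^{|\alpha|}T$. We expand every column of
$\Delta$ in this way. Then $\Delta$ becomes a convergent sum of integer multiples
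of determinants
\[ \det \left( \frac{\xi^{\alpha(j)}}{\alpha(j)!} \, P_{i}(f) \right), \]
and such a determinant has valuation at least $\sum_{j} |\alpha(j)|$. It vanishes
unless the operators $\xi^{\alpha(j)}$ are linearly independent over $\hat{K}$.

Let $\eta_{1},\hdots,\eta_{\sigma} \in \nn$ be a basis of $\hat{K}\nn$. This space
is closed under brackets. Hence every $\xi^{\alpha}$ with $|\alpha|<A$ is a
$\hat{K}$-linear combination of the operators
$\eta_{1}^{\beta_{1}} \cdots \eta_{\sigma}^{\beta_{\sigma}}$ with $|\beta|<A$.
There are at most $A^{\sigma}$ of these. Take
$A=\lfloor (\lambda/2)^{1/\sigma} \rfloor$. In a non-zero term at least
$\lambda/2$ of the indices $j$ satisfy $|\alpha(j)| \geq A$. Thus
\[ v(\Delta) \geq \lambda A/2 \geq C_{2} \lambda D^{1+1/\sigma} \]
for some constant $C_{2}>0$. Together with (\ref{equ:upper}) this gives
$D^{1/\sigma}=O(R^{\omega})$. But $D^{1/\sigma} \geq R^{\omega+1}$.
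\end{proof}

\begin{proof}[Proof of prop. \ref{pro:alg}]
Let $\Omega$ be an algebraic closure of $K$. Let $I$ be the space of polynomials
over $\Omega$, of degree at most $D$, that vanish at $gf$ for all $g \in S$. On an
affine variety of dimension greater than $\sigma$, the polynomials of degree at
most $D$ define a space of functions of dimension at least $\lambda$. So by lemma
\ref{lem:det} the common zero set of $I$ has dimension at most $\sigma$.

Let $Z=\XX \otimes_{\OO_{k}} \Omega$, a normal projective variety of dimension
$e$. Each $g \in H$ defines a point $w_{g}$ of $Z$ by $\phi(w_{g})=g\phi$ for
$\phi \in K$. Each $a \in H$ defines a birational map $\Phi_{a}$ of $Z$ by
$\phi \circ \Phi_{a}=a\phi$, and $\Phi_{a}(w_{g})=w_{ga}$. The points $w_{g}$ are
generic over $k$. Hence at these points $Z$ is smooth, every $\Phi_{a}$ is a local
isomorphism, and $f$ is a local embedding.

For $P \in I$ and $a \in S$ let $Z(P,a)$ be the support of the zero divisor of the
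rational function $P(af)$. If this function is zero, put $Z(P,a)=Z$. The degree of
$Z(P,a)$ is $O(DR^{\omega})$. Write $B=B_{R}$, so that $S=B^{\sigma+1}$, and define
\[ Y_{i} = \bigcap_{P \in I, \ a \in B^{i}} Z(P,a) \qquad (0 \leq i \leq \sigma+1). \]
A projective variety of degree $\beta$ is an intersection of hypersurfaces of
degree at most $\beta$. Any family of such hypersurfaces cuts $Z$ in at most
$\beta^{e} \deg Z$ irreducible components, by B\'{e}zout's inequality
\cite{Heintz}. So $Y_{i}$ has $O((DR^{\omega})^{e})$ components.

The set $Y_{i}$ contains $w_{g}$ for all $g \in B^{\sigma+1-i}$. Let $n_{i}$ be
the maximum of its dimension at these points. Then
\[ \sigma \geq n_{0} \geq n_{1} \geq \hdots \geq n_{\sigma+1} \geq 0, \]
so $n_{i}=n_{i+1}$ for some $i \leq \sigma$. Let $V$ be a component of $Y_{i+1}$
of dimension $n_{i}$ through a point $w_{g}$ with $g \in B^{\sigma-i}$. For
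$a \in B$ the strict transform $\Phi_{a}(V)$ lies in $Y_{i}$, passes through
$w_{ga}$ and has dimension $n_{i}$. Hence it is a component of $Y_{i}$.

The group $H$ acts by strict transforms on the irreducible subvarieties that
contain one of the points $w_{a}$, $a \in H$. Let $H'$ be the stabilizer of $V$,
and $c$ its corank. By lemma \ref{lem:box} the set $\Pi_{R}$ meets at least
$R^{c}$ cosets of $H'$. Thus $R^{c}=O((DR^{\omega})^{e})$, and for large $R$ we get
$c \leq e(e+1)(\omega+1)$.

The variety $V$ contains $w_{ga}$ for all $a \in H'$, and $\dim V \leq \sigma$.
Applying the field automorphism $g^{-1}$, we see that the Zariski closure of
$\{af : a \in H'\}$ in ${\mathbb A}^{q}_{K}$ has dimension at most $\sigma$. The
ideal of this set is stable under the action of $H'$ on coefficients. By descent
it is generated by polynomials with coefficients in $K^{H'}$. Such a polynomial
lies in the ideal if and only if it vanishes at $f$. The dimension of the closure
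is therefore $\trdeg(K/K^{H'})$.
\end{proof}

The last lemma of this section adapts the argument with first integrals of
\cite[section 4]{MR}.

\begin{lem}
\label{lem:fi}
Let $\nn$ be a Lie algebra of derivations of a field $E$, nilpotent of class at
most $2$, with $\dim_{E} E\nn=\sigma$. Let $\MM \subset E$ be its field of first
integrals, that is, the common kernel of its elements. Then
$\dim_{\MM} \MM\nn \leq \sigma+\sigma^{2}$.
\end{lem}
\begin{proof}
The space $\MM\nn$ is a Lie algebra over $\MM$ of class at most $2$. Let
$\eta_{1},\hdots,\eta_{\sigma} \in \nn$ be a basis of $E\nn$, and let
${\mathfrak c}$ be their centralizer in $\MM\nn$. Choose a basis
$\zeta_{1},\hdots,\zeta_{t} \in {\mathfrak c}$ of $E{\mathfrak c}$. If
$\xi=\sum a_{i}\zeta_{i}$ belongs to ${\mathfrak c}$, then
$0=[\eta_{j},\xi]=\sum \eta_{j}(a_{i})\zeta_{i}$ for all $j$, so $a_{i} \in \MM$.
Hence $\dim_{\MM} {\mathfrak c}=t \leq \sigma$. The $\MM$-linear map
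$\xi \mapsto ([\xi,\eta_{j}])_{j}$ sends $\MM\nn$ into ${\mathfrak c}^{\sigma}$ and
has kernel ${\mathfrak c}$.
\end{proof}

\section{Soluble lengths of groups of birational transformations}
\label{sec:sollen}
Fix $n \geq 1$ and define
\[ \omega=\omega_{n+1}, \quad m=n^{2}+n+1, \quad
\Lambda=\big(n+mn(mn+1)\big)(\omega+1), \quad r_{0}=(m+1)n\Lambda . \]
These numbers are bounded by a polynomial in $n$, so $\rho(r_{0})=O(\log (2n))$.
The induction requires a relative version of theorem \ref{teo:main}.

\begin{pro}
\label{pro:main}
Let $K$ be the function field of a rationally connected variety of dimension at
most $n$ over a number field $k$. Let $F \supset k$ be a subfield that is
algebraically closed in $K$, with $\kappa=\trdeg(K/F) \geq 1$. Every solvable
subgroup $G$ of $\Aut(K/F)$ satisfies
\[ l(G) \leq (2\kappa-1) j(n) + \kappa\, (\rho(r_{0})+2). \]
\end{pro}

Its core is the following alternative.

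\begin{pro}
\label{pro:alt}
In this setting suppose that $G$ has no non-trivial finite normal subgroup. Then
either $l(G) \leq \rho(r_{0})+2$, or $G$ preserves a field $E$, algebraically
closed in $K$, with $F \subsetneq E \subsetneq K$.
\end{pro}

We prepare the proof of prop. \ref{pro:alt}. Let $N \triangleleft G$ be given by
lemma \ref{lem:self}. The torsion elements of $N$ form a locally finite normal
subgroup of $G$. It is finite by theorem \ref{teo:PS}(2), hence trivial. So $N$ is
a $2$-step group. Let $N_{0} \triangleleft G$ be the subgroup defined in
prop. \ref{pro:lin}.

Since $F$ is algebraically closed in $K$, the tensor product
$K \otimes_{F} \hdots \otimes_{F} K$ with $i$ factors is a domain. Let $K_{i}$ be
its fraction field, with $K_{0}=F$. The group $G$ acts diagonally on $K_{i}$. By
prop. \ref{pro:poly} every finitely generated subgroup $H$ of $N_{0}$ has growth of
order $\omega$ on $K$. The field $K_{m}$ is generated by copies of $K$, so by
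(\ref{equ:comp}) the same holds on $K_{m}$. Note that $\trdeg(K_{m}/\Q) \leq mn$.

\begin{defi}
Let $H \subset N_{0}$ be a finitely generated subgroup. We denote by $E_{i}(H)$
the field of elements of $K_{i}$ with a finite $H$-orbit. It is the algebraic
closure of $K_{i}^{H}$ in $K_{i}$. We put $\delta_{i}(H)=\trdeg(K_{i}/K_{i}^{H})$.
We say that $H$ is \emph{stable} if $H \neq 1$ and every subgroup $H'$ of corank at
most $\Lambda$ satisfies $\delta_{1}(H')=\delta_{1}(H)$ and
$\delta_{m}(H')=\delta_{m}(H)$.
\end{defi}
For $H' \subset H$ we have $E_{i}(H) \subset E_{i}(H')$, with equality if and only
if $\delta_{i}(H')=\delta_{i}(H)$. Conjugation by $G$ permutes the stable subgroups.

\begin{lem}
\label{lem:stable}
If $N_{0}$ has a finitely generated subgroup of rank greater than $r_{0}$, then it
has a stable subgroup. The group generated by two stable subgroups is stable.
\end{lem}
\begin{proof}
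A non-trivial finitely generated subgroup that is not stable has a subgroup of
corank at most $\Lambda$ with a smaller value of $\delta_{1}+\delta_{m}$. This sum
is at most $(m+1)n$. So if we start from a group of rank greater than $r_{0}$, the
descent ends at a stable subgroup.

Let $H$ be generated by stable subgroups $A$ and $A'$, and let $i \in \{1,m\}$. The
stabilizer in $H$ of an element of $E_{i}(A) \cap E_{i}(A')$ contains a power of
each generator, so it has finite index. Thus $E_{i}(H)=E_{i}(A) \cap E_{i}(A')$.
If $H' \subset H$ has corank at most $\Lambda$, then
\[ E_{i}(H') \subset E_{i}(H' \cap A) \cap E_{i}(H' \cap A')
= E_{i}(A) \cap E_{i}(A') = E_{i}(H). \qedhere \]
\end{proof}

Let $Y$ be a normal projective variety over $F$ with function field $K$. A subgroup
$H$ of $\Bir(Y)$ is \emph{bounded} if its elements have bounded degree.
Equivalently, for each $\phi \in K$ the polar divisors of the functions $g\phi$,
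$g \in H$, have bounded degree. The end of the next proof recognizes such a group
from its invariants on a power of $Y$. For one map this idea appears in the work
of Bell, Moosa and Satriano \cite{BMS}.

\begin{lem}
\label{lem:bounded}
A stable subgroup $H$ with $E_{1}(H)=F$ is bounded.
\end{lem}
\begin{proof}
Complete a transcendence basis of $F$ over $\Q$ to one of $K$. By
prop. \ref{pro:chart} a subgroup $H'$ of corank at most $n(\omega+1)$ has a chart
$T=\Z_{p}\langle b,y \rangle$, where $b$ is a transcendence basis of $F$ and
$y=(y_{1},\hdots,y_{\kappa})$. The group $H'$ fixes $b$. So the Lie algebra $\nn$ of
the chart lies in the $\hat{K}$-span of the derivations $\partial/\partial y_{i}$.

By prop. \ref{pro:alg} and stability, the rank of $\nn$ is at least
$\delta_{1}(H)=\kappa$. Hence $\hat{K}\nn$ is the whole span of the
$\partial/\partial y_{i}$. The field of first integrals of $\nn$ is then
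$\MM=\Frac \Z_{p}\langle b \rangle$, and it contains $F$. Lemma \ref{lem:fi} gives
$\dim_{\MM} \MM\nn \leq \kappa+\kappa^{2} < m$.

Let $T_{m}=\Z_{p}\langle b,y^{(1)},\hdots,y^{(m)} \rangle$. The $m$ embeddings of $K$
in $\Frac T_{m}$ agree on $F$, and their images generate a field of transcendence
degree $m\kappa$ over $F$. So they define an embedding of $K_{m}$. With the diagonal
action on $T_{m}$, this is a chart for $H'$ on $K_{m}$. Its Lie algebra is the image
of $\nn$ under the $\MM$-linear map $\xi \mapsto \xi^{(1)}+\hdots+\xi^{(m)}$, so its
rank is less than $m$. A second use of prop. \ref{pro:alg} and stability gives
$\delta_{m}(H)<m$.

The fields $K_{i}$ and $K_{i+1}^{H}$ are linearly disjoint over $K_{i}^{H}$. Indeed
a shortest linear relation over $K_{i}$ between invariant elements, with one
coefficient equal to $1$, has invariant coefficients. Hence
\[ \delta_{i+1}(H)-\delta_{i}(H) = \kappa - \trdeg (K_{i+1}^{H}/K_{i}^{H}) \geq 0 . \]
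Since $\delta_{m}(H)<m$, this difference vanishes for some $i<m$. For this $i$ there
is a transcendence basis $u=(u_{1},\hdots,u_{\kappa})$ of $K_{i+1}$ over $K_{i}$ that
consists of $H$-invariant elements.

View $K_{i+1}$ as the function field of $Y_{K_{i}}$. An element $g \in H$ acts on it
as $g'g''$, where $g'$ acts on the scalars $K_{i}$ and $g''$ is the $K_{i}$-linear
extension of $g \in \Bir(Y)$. We have $g''u=(g')^{-1}u$. An automorphism of the
scalars preserves degrees, so the polar divisors of the functions $g''u_{j}$ have
degrees independent of $g$.

Each $\phi \in K$ satisfies a non-trivial relation $\sum_{j} P_{j}(u)\phi^{j}=0$,
where the $P_{j}$ are polynomials over $K_{i}$. Applying $g''$ we obtain
$\sum_{j} P_{j}(g''u)(g\phi)^{j}=0$. The zeros and poles of the non-zero
coefficients of this equation have bounded degree. Hence so do the poles of its
root $g\phi$.
\end{proof}

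\begin{rem}
\label{rem:weil}
We use Weil's regularization theorem \cite{Weil} in the following form (see
\cite{Yang}). Over $\overline{F}$, a bounded group $H \subset \Bir(Y)$ lies in an
algebraic group of automorphisms of some projective variety birational to $Y$. We
write $\overline{H}$ for the identity component of its Zariski closure.

Given two such varieties, the closure of $H$ in the product of the two algebraic
groups preserves the graph of the birational map between them. So it projects
isomorphically onto the closure of $H$ in each factor. Therefore the algebraic
group $\overline{H} \subset \Bir(Y_{\overline{F}})$ and its Lie algebra of rational
vector fields do not depend on the choice. Their construction respects inclusions
and conjugation.
\end{rem}

\begin{proof}[Proof of prop. \ref{pro:alt}]
Suppose first that all finitely generated subgroups of $N_{0}$ have rank at most
$r_{0}$. Then $\Aut(N_{0})$ acts faithfully on the rational Mal'cev Lie algebra of
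$N_{0}$, which has dimension at most $r_{0}$. By prop. \ref{pro:lin} the action of $G$
on $N/N_{0}$ is linear of dimension at most $n+1 \leq r_{0}$. So $G^{(\rho(r_{0}))}$
acts trivially on $N_{0}$ and on $N/N_{0}$.

The automorphisms of $N$ with this property have the form $g \mapsto g\,a(g)$, with
$a(g)$ in the center of $N_{0}$. They commute with each other. Hence
$G^{(\rho(r_{0})+1)}$ lies in $C_{G}(N)$, which is the center of $N$. We obtain
$l(G) \leq \rho(r_{0})+2$.

In the remaining case stable subgroups exist, and they form a directed family by
lemma \ref{lem:stable}. Let $E$ be the intersection of the fields $E_{1}(H)$ over
all stable $H$. Then $E=E_{1}(H)$ for any stable $H$ that maximizes $\delta_{1}$.
The field $E$ is $G$-invariant and algebraically closed in $K$. It is different from
$K$ because $H$ is infinite. If $E \neq F$ we are done.

Suppose $E=F$. Every stable $H$ with $E_{1}(H)=F$ is bounded by lemma
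\ref{lem:bounded}. The group $\overline{H}$ is nilpotent of class at most $2$. Its
rational invariants are invariant under a finite index subgroup of $H$, so they are
constant. By Rosenlicht's theorem $\overline{H}$ has an open orbit. Lemma
\ref{lem:fi}, applied to its Lie algebra ${\mathfrak h}$, gives
$\dim \overline{H} \leq \kappa+\kappa^{2} \leq r_{0}$.

Choose $H$ so that this dimension is maximal. For $g \in G$ the group
$\langle H,gHg^{-1} \rangle$ is stable, and its field $E_{1}$ is $F$. The connected
algebraic group attached to it contains $\overline{H}$ and $g\overline{H}g^{-1}$, so
by maximality it equals both. Thus $G$ normalizes $\overline{H}$ and acts linearly on
${\mathfrak h}$.

The group $G^{(\rho(r_{0}))}$ acts trivially on ${\mathfrak h}$. Since $\overline{H}$
is connected and the characteristic is $0$, it centralizes $\overline{H}$. A
birational map that commutes with $\overline{H}$ restricts to an equivariant
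automorphism of the open orbit $\overline{H}/\Sigma$. These automorphisms form the
group $N_{\overline{H}}(\Sigma)/\Sigma$, which has derived length at most $2$. Again
$l(G) \leq \rho(r_{0})+2$.
\end{proof}

\begin{proof}[Proof of prop. \ref{pro:main}]
We argue by induction on $\kappa$. A variety dominated by a rationally connected
variety is rationally connected. So every field between $k$ and $K$ is again the
function field of a rationally connected variety of dimension at most $n$.

By theorem \ref{teo:PS}(2) the group $G$ has a largest finite normal subgroup $Q$,
and $l(Q) \leq j(n)$. The quotient $G/Q$ acts faithfully on $K^{Q}$ and has no
non-trivial finite normal subgroup. We apply prop. \ref{pro:alt} to it.

In the first case $l(G) \leq j(n)+\rho(r_{0})+2$. In the second case $G/Q$ is an
extension of a subgroup of $\Aut(E/F)$ by a subgroup of $\Aut(K^{Q}/E)$. The
transcendence degrees of $E/F$ and $K^{Q}/E$ are positive and add up to $\kappa$.
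The induction hypothesis gives
\[ l(G) \leq j(n) + (2\kappa-2) j(n) + \kappa\, (\rho(r_{0})+2). \qedhere \]
\end{proof}

\begin{proof}[Proof of theorem \ref{teo:main}]
We may assume that $X$ is smooth and projective and that $G \neq 1$. Choose a
non-trivial element $g$ of $G^{(l(G)-1)}$. We may replace $G$ by a finitely generated
subgroup whose $(l(G)-1)$-th derived group contains $g$.

Spread out $X$ and the generators of $G$ over a finitely generated $\Q$-algebra.
After shrinking the base, every fiber is smooth and rationally connected
\cite[IV.3.11]{Kollar}, the generators restrict to birational transformations of
every fiber, and $g$ restricts to a non-trivial one. Restriction to a closed fiber
$X_{0}$ is a homomorphism $G \to \Bir(X_{0})$ whose image has derived length $l(G)$.
The variety $X_{0}$ is defined over a number field $k$. We conclude by
prop. \ref{pro:main} with $F=k$.
\end{proof}

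\begin{proof}[Proof of theorem \ref{teo:all}]
We may assume that the ground field is algebraically closed. Let
$X \dashrightarrow Z$ be the maximal rationally connected fibration. It is
canonical \cite[IV.5]{Kollar}, so it gives a homomorphism $\Bir(X) \to \Bir(Z)$. The
kernel acts faithfully on the generic fiber, to which theorem \ref{teo:main} applies.
It remains to treat $\Bir(Z)$.

The variety $Z$ is not uniruled \cite{GHS}. By \cite[Lemma 4.4 and Corollary 4.7]{PS14}
we can choose $Z$ projective and $\Q$-factorial, and such that all its birational
transformations are isomorphisms in codimension one. Then $\Bir(Z)$ acts linearly on
the finite dimensional $\Q$-vector space spanned by divisors modulo algebraic
equivalence.

An element of the kernel of this action sends an ample divisor to an ample divisor,
so it is an automorphism. The automorphisms that fix an ample numerical class form
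an algebraic group $A$ with finitely many components. Solvable subgroups of $A$ have
bounded derived length, because $A/A^{0}$ is finite and the adjoint representation
of $A^{0}$ has abelian kernel. Zassenhaus's theorem bounds the remaining linear
quotient.
\end{proof}

\section{Examples}
\label{sec:exa}
\subsection{The form of the bounds}
The group of triangular transformations
\[ \big( a_{1}(x_{2},\hdots,x_{n})\,x_{1}+b_{1}(x_{2},\hdots,x_{n}), \ \hdots, \
a_{n}x_{n}+b_{n} \big), \]
with rational coefficients $a_{i} \neq 0$ and $b_{i}$, has derived length $2n$
\cite{RUS}. So the optimal bound for $\Bir(\PP^{n}_{\C})$ is at least $2n$. Its exact
value remains open for $n \geq 3$.

Every finite group acts faithfully on some complex projective curve. Hence the bound
in theorem \ref{teo:all} must depend on the variety and not only on its dimension.

\subsection{Virtually abelian groups}
Write a finite solvable group as $Q=\Gamma/W$, with $\Gamma$ free of finite rank. The
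group $G_{Q}=\Gamma/[W,W]$ is finitely generated, virtually abelian and, by a classical
result, torsion-free. It maps onto $Q$, so $l(G_{Q}) \geq l(Q)$.

Results on finite subgroups, and bounds for the length of finite index subgroups,
give no obstruction to an action of $G_{Q}$ in any dimension. Theorem \ref{teo:main}
shows that $G_{Q}$ does not embed in $\Bir(\PP^{n}_{\C})$ once $l(Q)$ is large in terms
of $n$.

\subsection{The loss of rank}
The map $g(x_{1},x_{2})=(2x_{1},3x_{2})$ generates a group with growth of order $1$. A
power of $g$ has a chart whose Lie algebra has rank $1$, but no non-zero power of $g$
has a non-constant invariant rational function. So in prop. \ref{pro:alg} one cannot
ask for $H'$ to have finite index.

\end{document}
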